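\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bb}{\mathbf b}
\newcommand{\va}{\mathbf a}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\ngt}{\operatorname{neg}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Non-rational $f$-vectors and universality for face numbers of polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that there are $f$-vectors of convex polytopes that are not $f$-vectors of rational polytopes, in dimension $26$ and in every dimension $d\ge 34$. For instance, the polytope whose Gale transform is the root system $H_3$ is, up to projective transformations, the only polytope with its $f$-vector. More generally, we prove that the universality of realization spaces survives when the face lattice is forgotten and only the face numbers are prescribed. It follows that a subfield of $\RR$ suffices to realize all $f$-vectors if and only if it contains all real algebraic numbers, and that recognizing the $f$-vectors of $d$-polytopes with $d+4$ vertices is complete for the existential theory of the reals.
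\end{abstract}

\maketitle

\section{Introduction} \label{sec:introduction}

Two of the oldest problems about convex polytopes ask which face numbers can occur, and what the realizations of a given combinatorial type look like. Steinitz solved both in dimension three \cite{S06,S22}, where every polytope can be given rational coordinates. In higher dimensions the second problem has no simple answer. Perles found an $8$-polytope with $12$ vertices that has no rational realization \cite[Section 5.5]{Grunbaum}. Mn\"ev \cite{Mnev} proved that realization spaces of $d$-polytopes with $d+4$ vertices can be arbitrarily complicated, and Richter-Gebert \cite{RG96} proved the same for $4$-polytopes; see \cite{Z08} for a survey. Gouveia, Macchia and Wiebe \cite{GMW} relate the classical, Grassmannian, slack and Gale models of a realization space, and combine them to decide realizability and rationality for given combinatorial types.

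All of these results start from a face lattice. The $f$-vector $(f_0,\dots,f_{d-1})$, which only counts the faces of each dimension, carries far less information, and one might expect it to be blind to arithmetic. This is so for simplicial polytopes, which are all rational and whose $f$-vectors are described by the $g$-theorem \cite{BL81,St80}. Moreover, the inequalities that Stanley \cite{St87} derived for rational polytopes from toric geometry hold for all polytopes, by a theorem of Karu \cite{K04}. Brinkmann and Ziegler \cite{BZ18} showed that $f$-vectors can tell $4$-polytopes from cellular $3$-spheres. The corresponding question for rational and real polytopes has, to our knowledge, been open in every dimension $d\geq 4$:
\begin{center}
\emph{Is the $f$-vector of every polytope also the $f$-vector of a rational polytope?}
\end{center}
A non-rational polytope is not enough for a negative answer. One has to control every polytope with the same face numbers, whatever its combinatorial type.

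In this paper we show that the answer is negative. In dimension $26$, and in every dimension $d\ge34$, we give an explicit $f$-vector that is attained over a field $\KK\subseteq\RR$ if and only if $\sqrt5\in\KK$ (Theorem~\ref{THM:sqrt5}). This is an instance of a universality theorem for face numbers (Theorem~\ref{THM:universality}). Given any matroid of rank three, padded with points in general position, we compute in polynomial time a vector $f$ such that the polytopes with $f$-vector $f$ correspond bijectively to the realizations of the matroid, both taken up to projective equivalence. Hence every real algebraic number is needed to realize all $f$-vectors (Corollary~\ref{COR:fields}), and recognizing $f$-vectors is $\exists\RR$-complete already for $d$-polytopes with $d+4$ vertices (Corollary~\ref{COR:ETR}). Unless $\mathrm{NP}=\exists\RR$, no analogue of the $g$-theorem for these polytopes can be verified in polynomial time, even with a certificate.

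Our examples are Lawrence polytopes, a standard tool for turning point configurations into polytopes. That their face numbers depend only on an underlying matroid is due to Bayer and Sturmfels \cite{BS90}. The new ingredient is a converse (Theorem~\ref{THM:recognition}): under a numerical condition, \emph{every} polytope with the $f$-vector of a Lawrence polytope is itself a Lawrence polytope. We prove it in the Gale model, by counting faces through half-spaces. Related counts were used for simplicial polytopes by Lee \cite{L91} and Welzl \cite{W01}, and for oriented matroid ideals by Novik, Postnikov and Sturmfels \cite{NPS02}.

{\bf Organization of the paper.} In Section~\ref{sec:gale} we express the face numbers of a $d$-polytope with $d+4$ vertices in the Gale model, as a sum of two polynomials. In Section~\ref{sec:lawrence} we compute both polynomials for Lawrence polytopes and prove that these polytopes can be recognized from their $f$-vectors. In Section~\ref{sec:nonrational} we construct the explicit non-rational $f$-vectors. In Section~\ref{sec:universality} we prove the universality theorem and derive its consequences.

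\section{Face numbers in the Gale model} \label{sec:gale}

Let $P$ be a $d$-polytope with $n=d+4$ vertices. Its \emph{Gale transform} $B=(\bb_1,\dots,\bb_n)$ consists of the rows of an $n\times 3$ matrix whose columns form a basis of the affine dependencies among the vertices. Call a set $S\subseteq[n]$ \emph{cyclic} if $\sum_{i\in S}\lambda_i\bb_i=0$ for some coefficients $\lambda_i>0$. The empty set is cyclic. We write $\rk S$ for the dimension of the span of $\{\bb_i: i\in S\}$. All half-spaces below have the origin on their boundary.

We use the following standard facts; see \cite[Section 5.4]{Grunbaum} and \cite[Section 5]{GMW}.
\begin{enumerate}[label=(G\arabic*)]
\item The vertex sets of the faces of $P$, including $\emptyset$ and $P$, are the complements of the cyclic sets.
\item A configuration of $n$ vectors in $\RR^3$ is, up to positive scaling of the vectors, the Gale transform of an $(n-4)$-polytope with $n$ vertices if and only if every open half-space contains at least two of them. No scaling is needed if the vectors sum to zero.
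\item Two polytopes are projectively equivalent if and only if, after relabeling, their Gale transforms differ by a linear automorphism and positive scaling of the vectors.
\end{enumerate}
A polytope is \emph{defined over} a field $\KK\subseteq\RR$ if its vertices lie in $\KK^d$. Passing between a polytope and its Gale transform is linear algebra, so it can be done over any field over which one of the two is defined.

The affine dependencies among the vertices outside $S$ correspond to the linear functionals that vanish on $\{\bb_i:i\in S\}$. Hence the face associated to a cyclic set $S$ has dimension
\[
(n-|S|-1)-(3-\rk S)=d-(|S|-\rk S).
\]
Throughout the paper the variables $x$ and $y$ are related by $y=x+1$. We regard all polynomials as polynomials in $y$.

\begin{definition}
The \emph{face polynomial} of $P$ is
\begin{equation}\label{EQ:F}
F_P:=x^3\sum_{i=-1}^{d}f_i\,x^{d-i}=\sum_{S\text{ cyclic}}x^{|S|+3-\rk S},
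\end{equation}
where $f_{-1}=f_d=1$. It has degree $n$ and carries the same information as the $f$-vector.
\end{definition}

For vectors $\bb_1,\dots,\bb_n$ that span $\RR^r$, the hyperplanes $\bb_i^\perp$ with $\bb_i\ne0$ divide the dual space into relatively open \emph{cones}. One of them is $\{0\}$, and the full-dimensional ones are called \emph{regions}. For a cone $C$, let $\ngt(C)$ be the number of indices $i$ such that the functionals in $C$ are negative on $\bb_i$.

\begin{lemma}\label{LEM:euler}
If $\bb_1,\dots,\bb_n$ span $\RR^r$, then
\[
\sum_{C}(-1)^{\dim C}\,y^{\,n-\ngt(C)}=\sum_{S\text{ cyclic}}(-1)^{r-\rk S}\,x^{|S|}.
\]
\end{lemma}

\begin{proof}
Let $S^\vee$ be the closed cone of functionals that are nonnegative on all $\bb_i$ with $i\in S$. It is a union of cones $C$, and $y^{n-\ngt(C)}$ is the sum of $x^{|S|}$ over all $S$ with $C\subseteq S^\vee$. So the left-hand side equals
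\[
\sum_{S\subseteq[n]}x^{|S|}\sum_{C\subseteq S^\vee}(-1)^{\dim C}.
\]
The inner sum is the Euler characteristic with compact support of $S^\vee$. It is $(-1)^{\dim S^\vee}$ if $S^\vee$ is a linear subspace, and $0$ otherwise. By Farkas' lemma, $S^\vee$ is a linear subspace if and only if $S$ is cyclic, and then its dimension is $r-\rk S$.
\end{proof}

We return to the Gale transform of $P$, so $r=3$. Let $E_P$ be the polynomial in Lemma~\ref{LEM:euler}, and let $T_j$ be the sum of $x^{|S|}$ over the cyclic sets of rank $j$. Comparing the lemma with \eqref{EQ:F} gives the decomposition
\begin{equation}\label{EQ:decomp}
F_P=E_P+R_P,\qquad R_P:=(x+1)T_2+(x^2-1)T_1+(x^3+1)T_0 .
\end{equation}
We need three parameters of the Gale transform:
\[
\nu:=\min_{C\ne\{0\}}\ngt(C),\qquad \kappa:=\max_C\,\ngt(C),\qquad z:=\#\{i:\bb_i=0\}.
\]
By (G2) we have $\nu\ge2$.

\begin{proposition}\label{PROP:gale}
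Let $P$ be a $d$-polytope with $n=d+4$ vertices.
\begin{enumerate}[label=(\roman*)]
\item The degree of $R_P$ is at most $n-2\nu+1$.
\item The degree of $y^n-F_P$ is exactly $n-\nu$.
\item The lowest term of $E_P$ has degree $n-\kappa$, and $n-\kappa\ge\nu+z$.
\item $E_P(1)=-1$ and $E_P'(1)=-z$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) A plane through the origin has at least $\nu$ of the vectors strictly on each side, so it contains at most $n-2\nu$ of them. A set of rank $j\le 2$ can be enlarged by $2-j$ elements to a set of rank $2$. Hence $\deg T_j\le n-2\nu-(2-j)$ for $j\le2$, which gives the bound.

(ii) A set is cyclic of rank $3$ if and only if its vectors lie in no closed half-space. Since $y^n=\sum_{S\subseteq[n]}x^{|S|}$, we get
\[
y^n-F_P=\sum_{S\text{ in a closed half-space}}x^{|S|}\;-\;(xT_2+x^2T_1+x^3T_0).
\]
The first sum has degree $n-\nu$. The term in parentheses has degree at most $n-2\nu+1<n-\nu$.

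(iii) If $C$ is not a region, then some $\bb_i\neq0$ vanishes on $C$. A small perturbation of a functional in $C$ becomes negative on $\bb_i$ and stays negative wherever it was negative. So $\kappa$ is attained only by regions. All regions contribute to $E_P$ with the same sign, and therefore the coefficient of $y^{n-\kappa}$ is nonzero. Finally, for a region $C$ we have
\begin{equation}\label{EQ:opposite}
\ngt(C)+\ngt(-C)=n-z,
\end{equation}
so $\kappa\le n-z-\nu$.

(iv) The cyclic sets with at most one element are the empty set and the $z$ singletons given by zero vectors. They have rank $0$, so $E_P\equiv-1-zx \pmod{x^2}$.
\end{proof}

Thus the $f$-vector determines $\nu$. If $\nu$ is large compared to $n$, then $E_P$ and $R_P$ occupy different ranges of degrees, and the $f$-vector determines each of them.

\section{Lawrence polytopes} \label{sec:lawrence}

Let $M$ be a simple matroid of rank three. We call its elements \emph{points} and its flats of rank two \emph{lines}, so any two points lie on exactly one line. Let $\delta_p$ be the number of lines through the point $p$. A \emph{realization} of $M$ over $\KK$ is a family $A=(\va_p)$ of vectors in $\KK^3$ with matroid $M$, which we view as a point configuration in the projective plane.

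A \emph{weighting} $w$ of $M$ assigns a positive integer $w_p$ to each point. We write
\[
w_\ell:=\sum_{p\in\ell}w_p,\qquad m:=\sum_p w_p,\qquad \omega:=\max_\ell w_\ell
\]
for the weight of a line $\ell$, the total weight, and the largest weight of a line.

\begin{definition}
Let $A$ be a real realization of $M$, let $w$ be a weighting with $m-\omega\ge2$, and let $z\geq0$. The \emph{Lawrence polytope} $\Lambda(A,w,z)$ is the polytope whose Gale transform consists of $w_p$ copies of $\va_p$ and $w_p$ copies of $-\va_p$ for each point $p$, together with $z$ zero vectors.
\end{definition}

These vectors sum to zero and have $\nu=m-\omega$. So the polytope exists by (G2), and it can be defined over any field over which $A$ is. It has $n=2m+z$ vertices and dimension $n-4$. The zero vectors correspond to taking $z$ pyramids.

For any weighted matroid $(M,w)$, realizable or not, let $c:=2+2\sum_\ell(|\ell|-1)$ and define
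\begin{align}
E_{M,w}&:=y^m-2\sum_\ell y^{w_\ell}+2\sum_p\delta_p\,y^{w_p}-c, \label{EQ:E}\\
G_{M,w}&:=\sum_\ell\big(y^{2w_\ell}-1\big)+2\sum_{\ell}\sum_{p\in\ell}\big(y^{w_\ell}-y^{w_\ell+w_p}\big)+\sum_p(\delta_p+y-2)\big(y^{w_p}-1\big)^2, \label{EQ:G}\\
F_{M,w,z}&:=y^{m+z}\,E_{M,w}+y^{z+1}\big(G_{M,w}+y^2-3y+3\big). \label{EQ:FM}
\end{align}

\begin{proposition}\label{PROP:lawrence}
If $A$ realizes $M$ and $P=\Lambda(A,w,z)$, then $E_P=y^{m+z}E_{M,w}$ and $F_P=F_{M,w,z}$. Moreover,
\begin{equation}\label{EQ:squares}
G_{M,w}\equiv-x^2\sum_pw_p^2\pmod{x^3}.
\end{equation}
\end{proposition}

\begin{proof}
Each zero vector multiplies $E_P$ and all $T_j$ by $y$, so we may assume $z=0$. Each line $\ell$ gives two one-dimensional cones, on which $\ngt=m-w_\ell$. Each point $p$ gives $2\delta_p$ two-dimensional cones, on which $\ngt=m-w_p$. By Euler's formula there are $c$ regions, and on them $\ngt=m$. This proves $E_P=y^mE_{M,w}$.

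Next, $T_0=1$ and $T_1=\sum_p(y^{w_p}-1)^2$. Let $T_2^\ell$ be the contribution to $T_2$ of the sets that span the plane of the line $\ell$. Lemma~\ref{LEM:euler}, applied with $r=2$ to the $2w_\ell$ vectors in this plane, gives
\[
y^{2w_\ell}-2\sum_{p\in\ell}y^{w_\ell+w_p}+2|\ell|\,y^{w_\ell}=T_2^\ell-\sum_{p\in\ell}(y^{w_p}-1)^2+1 .
\]
Summing over $\ell$, we find $T_2+(y-2)T_1=G_{M,w}$. Since $x^2-1=y(y-2)$ and $x^3+1=y(y^2-3y+3)$, the formula for $F_P$ follows from \eqref{EQ:decomp}. Finally, cyclic sets of rank two have at least three elements, so $x^3$ divides $T_2$. This gives \eqref{EQ:squares}.
\end{proof}

\begin{example}\label{EX:H3}
The root system $H_3$ consists of the $30$ vertices of the icosidodecahedron. Its $15$ antipodal pairs form a matroid with six lines of five points, ten lines of three points and fifteen lines of two points. Every point lies on six lines. With all weights equal to $1$ we have $m=15$ and $\omega=5$. The corresponding Lawrence polytope $P_H$ has dimension $26$, and
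\begin{align*}
E_{P_H}&=y^{30}-12y^{20}-20y^{18}-30y^{17}+180y^{16}-120y^{15},\\
R_{P_H}&=6y^{11}-50y^7+60y^6-45y^5+15y^4+91y^3-108y^2+32y.
\end{align*}
Expanding the sum in powers of $x$ gives $x^3(1+1385x+\dots+30x^{26}+x^{27})$. The $1385$ facets correspond to $15$, $140$ and $1230$ minimal nonempty cyclic sets of sizes $2$, $3$ and $4$.
\end{example}

We now prove the converse of Proposition~\ref{PROP:lawrence}. Notice that it assumes nothing about $Q$ beyond its face numbers, and that $M$ need not be realizable.

\begin{theorem}\label{THM:recognition}
Let $(M,w)$ be a weighted matroid and let $z\ge0$. Suppose that
\[
m>3\omega+z,\qquad\text{or}\qquad m=3\omega\ \text{ and }\ z=0.
\]
Let $Q$ be a $d$-polytope with $d+4$ vertices, defined over $\KK$, such that $F_Q=F_{M,w,z}$. Then $Q$ is projectively equivalent to a Lawrence polytope $\Lambda(A',w',z)$, where $A'$ is a realization over $\KK$ of a matroid $M'$, and
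\[
E_{M',w'}=E_{M,w},\qquad G_{M',w'}=G_{M,w}.
\]
In particular, $(M',w')$ and $(M,w)$ have the same $m$ and the same $\omega$.
\end{theorem}

\begin{proof}
Put $n=2m+z$ and $\nu=m-\omega$. The hypothesis says that $n<3\nu$, or that $n=3\nu$ and $z=0$. Let $E:=y^{m+z}E_{M,w}$ and $R:=F_{M,w,z}-E$.

From \eqref{EQ:E}--\eqref{EQ:FM} we see that $\deg R\le2\omega+z+1=n-2\nu+1$ and that $y^n-E$ has degree $m+z+\omega=n-\nu$. The lowest term of $E$ has degree $m+z\ge\nu+2$, because $c>0$ and $\omega\geq2$. The identities $\sum_p\delta_p=\sum_\ell|\ell|$ and $\sum_p\delta_pw_p=\sum_\ell w_\ell$ give $E_{M,w}(1)=-1$ and $E_{M,w}'(1)=m$. Hence $E(1)=-1$ and $E'(1)=-z$.

The polytope $Q$ has $\deg F_Q=n$ vertices. Let $\nu_Q,\kappa_Q,z_Q$ be the parameters of its Gale transform. Since $y^n-F_Q$ has degree $n-\nu$, Proposition~\ref{PROP:gale}(ii) gives $\nu_Q=\nu$. Consider
\[
D:=E_Q-E=R-R_Q .
\]
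By parts (i), (iii) and (iv) of that proposition, $D$ has degree at most $n-2\nu+1$, it is divisible by $y^\nu$, and $D(1)=0$. We claim that $D=0$.

If $n<3\nu$, then $D$ is a scalar multiple of $y^\nu$, and $D(1)=0$ proves the claim. If $n=3\nu$ and $z=0$, then $D=\alpha y^\nu+\beta y^{\nu+1}$. When $z_Q>0$, part (iii) gives $\alpha=0$, and then $\beta=0$. When $z_Q=0$, part (iv) gives $D'(1)=0$ in addition to $D(1)=0$, and again $\alpha=\beta=0$.

Thus $E_Q=E$. Comparing derivatives at $1$ gives $z_Q=z$, and comparing lowest terms gives $\kappa_Q=m$. So every region $C$ has $\ngt(C)\le m$. By \eqref{EQ:opposite} we also have $\ngt(C)+\ngt(-C)=2m$, and therefore $\ngt(C)=m$ for all regions.

Let $\bb$ be a nonzero vector of the Gale transform of $Q$, and take two regions that are adjacent along $\bb^\perp$. Their values of $\ngt$ differ by the number of vectors that are positive multiples of $\bb$ minus the number of those that are negative multiples of $\bb$. These two numbers are therefore equal. So, up to positive scaling, the Gale transform of $Q$ is that of a Lawrence polytope $\Lambda(A',w',z)$ of total weight $m$, where $A'$ consists of vectors of the Gale transform and can be taken over $\KK$.

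By Proposition~\ref{PROP:lawrence}, the equalities $E_Q=E$ and $R_Q=R$ are the two stated identities. The degrees of the two highest terms of $E_{M,w}$ are $m$ and $\omega$.
\end{proof}

\section{Non-rational $f$-vectors} \label{sec:nonrational}

We first show that the numbers of lines in Example~\ref{EX:H3} force the golden ratio. In dual form, this is the classical description of Clebsch hexagons, the hexagons with ten Brianchon points; see Dye \cite{Dye}. We include a proof.

\begin{lemma}\label{LEM:clebsch}
Let $\KK\subseteq\RR$ be a field. There is a set of $15$ points in $\PP^2(\KK)$ such that six lines contain exactly five of the points and ten lines contain exactly three, if and only if $\sqrt5\in\KK$. Such a set is unique up to real projective transformations.
\end{lemma}

\begin{proof}
Suppose such a set is given, and let $d_p$ be the number of five-point lines through $p$. Then $\sum_p d_p=30$ and $\sum_p\binom{d_p}2\le\binom62$, so
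\[
\sum_p(d_p-2)^2=2\sum_p\binom{d_p}{2}-30\le0 .
\]
Hence no three of the six lines are concurrent, and the $15$ points are their pairwise intersections.

Dualizing, we obtain six points $1,\dots,6$ with no three collinear. The three-point lines become the perfect matchings of $\{1,\dots,6\}$ whose three joining lines are concurrent. So ten of the fifteen matchings are concurrent. The three diagonal points of a quadrangle are not collinear, and therefore each of the $15$ pairs belongs to at most two concurrent matchings. Since $10\cdot3=15\cdot2$, each pair belongs to exactly two.

Label the points so that $\{12,34,56\}$ is not concurrent. Then the six matchings that share exactly one pair with it are concurrent, and so are four of the remaining eight. Choose coordinates over $\KK$ in which $12$, $34$ and $56$ are the coordinate lines. The six points become
\[
(0,1,a_1),\ (0,1,a_2),\quad (b_1,0,1),\ (b_2,0,1),\quad (1,c_1,0),\ (1,c_2,0),
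\]
with all parameters nonzero. The line through $(0,1,a_i)$ and $(b_j,0,1)$ meets the line $56$ at $(-a_ib_j,1,0)$. So the two concurrent matchings that contain $56$ give $a_1b_1=a_2b_2$ and $a_1b_2=a_2b_1$. As the points are distinct, $a_2=-a_1$ and $b_2=-b_1$. By cyclic symmetry, $c_2=-c_1$.

Each of the eight remaining matchings joins $(0,1,a)$ to $(b,0,1)$, joins $(-b,0,1)$ to $(1,c,0)$, and joins $(1,-c,0)$ to $(0,1,-a)$, for one choice of $a=\pm a_1$, $b=\pm b_1$, $c=\pm c_1$. The determinant of the equations of these three lines is
\[
\det\begin{bmatrix}1&ab&-b\\-c&1&-bc\\ac&a&1\end{bmatrix}=1+4u-u^2,\qquad u:=abc .
\]
It vanishes for some choice of signs, so $u=2\pm\sqrt5$ and $\sqrt5\in\KK$.

Conversely, take $a_1=b_1=1$ and $c_1=2+\sqrt5$. Three points on distinct coordinate lines have determinant $1\pm c_1\neq0$, so no three of the six points are collinear. Exactly $6+4$ matchings are concurrent, and dualizing gives the required set.

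Finally, diagonal transformations change $(a,b,c)$ arbitrarily while preserving $u$, and changing the sign of $a$ only relabels points. So the set depends only on $|u|\in\{\sqrt5+2,\sqrt5-2\}$. Exchanging the first two coordinates replaces $u$ by $1/u$, which interchanges these two values.
\end{proof}

For $b\ge0$, let $M_b$ be the matroid obtained from that of Example~\ref{EX:H3} by adding $b$ points in general position. Give weight $1$ to the $15$ original points and weight $2$ to the new ones. Then $m=15+2b$ and $\omega=5$. Let $P_{b,z}$ be a Lawrence polytope of this weighted matroid with $z$ zero vectors. It has dimension $26+4b+z$, and $P_{0,0}=P_H$.

\begin{theorem}\label{THM:sqrt5}
Suppose that $0\le z<2b$, or that $b=z=0$. Then the $f$-vector of $P_{b,z}$ is the $f$-vector of a polytope defined over $\KK$ if and only if $\sqrt5\in\KK$. In particular, for $d=26$ and for every $d\ge34$, some $d$-polytope has an $f$-vector that no rational polytope has. Moreover, every polytope with the $f$-vector of $P_H$ is projectively equivalent to $P_H$.
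\end{theorem}

\begin{proof}
If $\sqrt5\in\KK$, then $M_b$ is realizable over $\KK$ by Lemma~\ref{LEM:clebsch}, and Proposition~\ref{PROP:lawrence} gives a polytope over $\KK$ with the required $f$-vector.

Conversely, let $Q$ be defined over $\KK$ and have the $f$-vector of $P_{b,z}$. Theorem~\ref{THM:recognition} applies. It gives a weighted matroid $(M',w')$, realized over $\KK$, whose polynomials $E$ and $G$ are those of the weighted matroid $M_b$. In particular, all lines of $M'$ have weight at most $5$. We determine the points and lines of $M'$ by comparing coefficients.

\emph{Points.} Reducing \eqref{EQ:G} modulo $2$ shows that, for $j\ge1$, the coefficient of $y^{2j+1}$ in $G$ has the parity of the number of points of weight $j$. So for each $j\geq3$, the matroid $M'$ has an even number of points of weight $j$. Two such points would span a line of weight at least $6$, so there are none. Call points of weight $1$ \emph{light} and points of weight $2$ \emph{heavy}. The total weight is $15+2b$, and by \eqref{EQ:squares} the squares of the weights sum to $15+4b$. Hence $M'$ has $15$ light points and $b$ heavy points.

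\emph{Lines.} Let $L_j$ be the number of lines of weight $j$, and let $I_{i,j}$ be the number of incidences between points of weight $i$ and lines of weight $j$. The coefficients of $y^3,y^4,y^5$ in $E$ show that $M'$ has the same values of $L_3,L_4,L_5$ as $M_b$, namely
\[
L_3=10+15b,\qquad L_4=\binom b2,\qquad L_5=6 .
\]
The coefficient of $y^7$ in $G$ is $-2I_{2,5}$, and it vanishes for $M_b$. So each line of weight $5$ in $M'$ consists of five light points, and $I_{1,5}=30$. The coefficient of $y^6$ in $G$ is $L_3-2I_{1,5}-2I_{2,4}$. So $I_{2,4}$ has the same value for $M'$ as for $M_b$, which is $2L_4$. Hence each line of weight $4$ consists of two heavy points. It follows that every line through a heavy and a light point has weight $3$, and there are $15b$ such lines. The remaining ten lines of weight $3$ consist of three light points each.

The light points of $M'$ therefore satisfy the conditions of Lemma~\ref{LEM:clebsch}, and $\sqrt5\in\KK$. For $b=z=0$, the uniqueness in that lemma and (G3) show that $Q$ is projectively equivalent to $P_H$. The dimensions $26+4b+z$ with $b\ge2$ and $0\le z\le3$ cover all $d\geq34$.
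\end{proof}

\begin{remark}
The number of vertices is as small as possible relative to the dimension, since $d$-polytopes with at most $d+3$ vertices have rational realizations \cite[Section 5.5]{Grunbaum}. The flag vector and the $cd$-index each determine the $f$-vector, so these invariants also distinguish real polytopes from rational ones.
\end{remark}

\section{Universality for $f$-vectors} \label{sec:universality}

In the previous section we read off from the $f$-vector only as much of the matroid as we needed. With generic weights we can read off all of it.

\begin{definition}
A weighting $w$ of $M$ is \emph{generic} if the following conditions hold.
\begin{enumerate}[label=(\alph*)]
\item The weights of the points are distinct and lie in $[W,2W)$ for some integer $W$.
\item The weights of the lines are distinct.
\item If $p\in\ell$, then $w_\ell+w_p$ is not the weight of a line, and it differs from $w_{\ell'}+w_{p'}$ for every line $\ell'$ and point $p'$ with $(\ell',p')\ne(\ell,p)$.
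\end{enumerate}
\end{definition}

\begin{lemma}\label{LEM:weights}
If $M$ has $e$ points, then a generic weighting with $W=4e^5$ can be computed in time polynomial in $e$.
\end{lemma}

\begin{proof}
Apart from the range of the weights, the conditions say that fewer than $4e^5$ linear forms in the weights do not vanish. None of these forms is identically zero. For (c), this is because the form $w_\ell+w_p$ has coefficient $2$ at $p$ and coefficient $1$ at the other points of $\ell$. Choose the weights one at a time. Each form excludes at most one value of the last variable that occurs in it, so an admissible integer in $[W,2W)$ always remains.
\end{proof}

\begin{lemma}\label{LEM:decode}
Let $w$ be a generic weighting of $M$. If a weighted matroid $(M',w')$ satisfies $E_{M',w'}=E_{M,w}$ and $G_{M',w'}=G_{M,w}$, then it is isomorphic to $(M,w)$.
\end{lemma}

\begin{proof}
Both have total weight $m$. For any weighted matroid, the smallest positive exponent in \eqref{EQ:E} is the smallest weight of a point, because every line is heavier than its points. So all points of $M'$ have weight at least $W$, and all its lines have weight at least $2W$.

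The terms of $E$ with exponents in $[W,2W)$ therefore come only from points, in both matroids. It follows that $M'$ has a point of weight $w_p$ for every point $p$ of $M$. These points already have total weight $m$, so $M'$ has no others. We identify the points of $M$ and $M'$ through their weights. The same terms of $E$ show that the numbers $\delta_p$ agree. The remaining terms show that the lines of $M'$ and of $M$ have the same multiset of weights. By (b), there is a unique weight-preserving bijection $\ell\mapsto\ell^*$ from the lines of $M$ to those of $M'$.

The first and third sums in \eqref{EQ:G} now agree for $M$ and $M'$. Hence so do the second sums:
\[
\sum_\ell\sum_{p\in\ell}\big(y^{w_\ell}-y^{w_\ell+w_p}\big)=\sum_\ell\sum_{p\in\ell^*}\big(y^{w_\ell}-y^{w_\ell+w_p}\big).
\]
Let $p\in\ell$. By (c), the coefficient of $y^{w_\ell+w_p}$ on the left is $-1$, and this exponent can occur on the right only if $p\in\ell^*$. Thus $\ell\subseteq\ell^*$. The two lines have the same weight, so they are equal.
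\end{proof}

Call $M$ \emph{sparse} if every line contains less than one sixth of the points. Adding a point in general position creates only two-point lines, and it does not affect realizability over any subfield of $\RR$. So every matroid with $e$ points becomes sparse after adding at most $5e$ such points.

\begin{theorem}\label{THM:universality}
Given a sparse simple matroid $M$ of rank three, one can compute in polynomial time an integer $d$ and a vector $f=(f_0,\dots,f_{d-1})\in\ZZ^d$ with $f_0=d+4$ and with the following properties.
\begin{enumerate}[label=(\roman*)]
\item The projective equivalence classes of $d$-polytopes with $f$-vector $f$ are in bijection with the projective equivalence classes of real realizations of $M$, by means of the Gale transform.
\item For every field $\KK\subseteq\RR$, there is a polytope defined over $\KK$ with $f$-vector $f$ if and only if $M$ is realizable over $\KK$.
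\end{enumerate}
\end{theorem}

\begin{proof}
Let $M$ have $e$ points, and let $k<e/6$ be the size of its largest line. Take the weighting $w$ of Lemma~\ref{LEM:weights}. Then
\[
3\omega<6kW<eW\le m,
\]
so the hypothesis of Theorem~\ref{THM:recognition} holds with $z=0$. Put $d=2m-4$ and expand $F_{M,w,0}$ in powers of $x$. This takes polynomial time, since $m<8e^6$. The two highest terms are $x^{d+4}+(d+4)x^{d+3}$.

Suppose first that the expansion is not of the form $x^3\sum_{i=-1}^d f_ix^{d-i}$ with $f_d=1$. Then $M$ has no real realization by Proposition~\ref{PROP:lawrence}, and we may take $f=(d+4,0,\dots,0)$.

Otherwise, let $f$ be the vector of coefficients $f_0,\dots,f_{d-1}$. By Proposition~\ref{PROP:lawrence}, each realization $A$ of $M$ over $\KK$ gives a polytope $\Lambda(A,w,0)$ over $\KK$ with $f$-vector $f$. By Theorem~\ref{THM:recognition} and Lemma~\ref{LEM:decode}, each polytope over $\KK$ with $f$-vector $f$ is projectively equivalent to one of these. This proves (ii).

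The weights of the points are distinct, so the Gale transform of $\Lambda(A,w,0)$ determines which of its directions belongs to which point of $M$. By (G3), two polytopes $\Lambda(A,w,0)$ and $\Lambda(A',w,0)$ are thus projectively equivalent if and only if the labeled configurations $A$ and $A'$ are. This proves (i).
\end{proof}

\begin{corollary}\label{COR:fields}
Let $\KK\subseteq\RR$ be a field. Every $f$-vector of a polytope is the $f$-vector of a polytope defined over $\KK$ if and only if $\KK$ contains all real algebraic numbers.
\end{corollary}

\begin{proof}
By Tarski's transfer principle, every combinatorial type of polytope has a realization over the real algebraic numbers. This proves one direction.

For the other, let $\alpha\notin\KK$ be a real algebraic number. Let $N\subset\mathbb C$ be the normal closure of $\QQ(\alpha)$, and let $L=N\cap\RR$. Mac Lane \cite{ML36} proved that for every number field $L$ there is a matroid of rank three that is realizable over $L$, and only over those fields of characteristic zero that contain a copy of $L$. Any copy of our $L$ inside $\RR$ lies in $N\cap\RR$, so it equals $L$ and contains $\alpha$. The matroid is therefore realizable over $\RR$ but not over $\KK$. Make it sparse and apply Theorem~\ref{THM:universality}(ii).
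\end{proof}

Recall that $\exists\RR$ is the class of decision problems that reduce in polynomial time to the solvability over $\RR$ of a system of polynomial equations and inequalities with integer coefficients.

\begin{corollary}\label{COR:ETR}
It is $\exists\RR$-complete to decide whether a given vector $(f_0,\dots,f_{d-1})$ with $f_0=d+4$, written in binary, is the $f$-vector of a $d$-polytope.
\end{corollary}

\begin{proof}
Deciding whether a matroid of rank three is realizable over $\RR$ is $\exists\RR$-complete; see \cite{KMM24}, which builds on \cite{Mnev}. Removing loops and parallel elements and making the matroid sparse do not change the answer. So Theorem~\ref{THM:universality} proves hardness.

A problem lies in $\exists\RR$ if its positive instances have real certificates that can be verified in polynomial time on a real RAM \cite{EHM}. We use the Gale transform as a certificate. Its arrangement has $O(d^2)$ cones, from which we check (G2) and compute $E_P$. We have $T_0=y^z$, and $T_1$ is the sum of $y^z(y^a-1)(y^b-1)$ over the lines spanned by the vectors, where $a$ and $b$ count the vectors on the two rays. We obtain $T_2$ by applying Lemma~\ref{LEM:euler} in each of the $O(d^2)$ planes spanned by the vectors. Then \eqref{EQ:decomp} gives the $f$-vector.
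\end{proof}

These results show that prescribing face numbers can be as restrictive as prescribing a face lattice: it can determine a polytope up to projective transformations, force any real number field, or encode an arbitrary instance of the existential theory of the reals. Our method does not reach low dimensions, because it needs Gale transforms with many vectors in every half-space. Theorem~\ref{THM:sqrt5} covers $d=26$, $30$, $31$ and all $d\ge34$. In the remaining dimensions $d\geq4$, and in particular for $4$-polytopes, we do not know whether every $f$-vector is rational.

\end{document}
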